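\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\zet}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Part}{\mathcal{P}}
\newcommand{\Fam}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Lamplighters, free spaces and random trees]{Lamplighter groups, Lipschitz-free spaces and random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

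\begin{abstract}
We construct a finitely generated group $G$ whose lamplighter group $\zet_2\wr G$ embeds bi-Lipschitz into $\ell_1$, although the Lipschitz-free space $\F(G)$ does not embed into $L_1$. Hence stochastic embeddability into trees, which is sufficient for both embeddings, is not necessary for the first one. In the other direction, we prove that an embedding of $\F(M)$ into $L_1$, for an arbitrary $n$-point metric space $M$, yields Lipschitz random partitions of $M$ at every scale, with a loss polynomial in $\log\log n$.
\end{abstract}
\maketitle

\section*{Introduction}
Lamplighter metrics and transportation cost metrics are two standard ways of building a large metric space over a small one. Both embed into $L_1$ as soon as the small space is approximated by random trees. It is natural to ask whether this condition is necessary, and whether the two embedding problems are equivalent. To our knowledge both questions have been open. We answer the second question, and the first one for lamplighters, in the negative. The counterexample is a finitely generated group.

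\subsection*{Lamplighters and Lipschitz-free spaces.}
Let $G$ be a finitely generated group with a word metric. The elements of the \emph{lamplighter group} $\zet_2\wr G$ are the pairs $(F,x)$ with $F\subset G$ finite and $x\in G$. For the usual generators, the distance between $(F,x)$ and $(F',x')$ is $|F\triangle F'|$ plus the length of a shortest walk from $x$ to $x'$ that visits every point of $F\triangle F'$.

The \emph{Lipschitz-free space} $\F(M)$ over a metric space $(M,d)$ is the completion of the space of finitely supported signed measures $\sigma$ on $M$ of total mass zero, under the norm
\[
\|\sigma\|=\sup\Big\{\int g\,d\sigma:\ g\colon M\to\Rea\text{ is $1$-Lipschitz}\Big\}.
\]
The norm of a difference of two probability measures is their transportation cost, or Wasserstein, distance. Deciding when $\F(M)$ embeds into $L_1$ is one of the main problems about these spaces, see the introduction of \cite{Ga}.

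We say that $M$ \emph{embeds stochastically into trees} if there is $K$ such that every finite subset of $M$ carries a random tree metric $d'$ with $d'\geq d$ and $\E d'\leq Kd$. The notion is due to Bartal \cite{Ba}. Under this condition $\F(M)$ embeds into an $L_1$-space, see \cite{Ch,BMSZ,Ga}. Baudier, Motakis, Schlumprecht and Zs\'ak \cite{BMSZ} proved that the lamplighter metric over $M$ does as well. The case of free groups had been obtained by Cornulier, Stalder and Valette \cite{CSV}. Obstructions for $\F(M)$ have been found for particular families of spaces, such as Hamming cubes \cite{KN}, grids \cite{NS,GO,GORY} and diamond graphs \cite{BGS}.
\medskip

Our main result is the following.
\begin{thm*}
There is a finitely generated group $G$ such that
\begin{itemize}
\item $\zet_2\wr G$ embeds bi-Lipschitz into $\ell_1$;
\item $\F(G)$ does not embed bi-Lipschitz into $L_1$.
\end{itemize}
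In particular, $G$ does not embed stochastically into trees.
\end{thm*}

We do not settle whether an embedding of $\F(M)$ into $L_1$ forces a stochastic embedding of $M$ into trees. We do prove a partial converse, valid for every finite metric space. It concerns the random partitions from which such trees are usually assembled.

\begin{thm*}
Let $M$ be a metric space with $n\geq 4$ points such that $\F(M)$ is $D$-isomorphic to a subspace of $L_1$. Then for every $\Delta>0$ there is a random partition of $M$ into sets of diameter at most $\Delta$ which separates any $x,y\in M$ with probability at most
\[
CD(\log\log n)^3\,\frac{d(x,y)}{\Delta},
\]
where $C$ is a universal constant.
\end{thm*}

\subsection*{Preliminaries and notations}
We write $[n]=\{1,\dots,n\}$ and denote closed balls by $B(x,r)$. Nonnegative functions on a countable set are identified with measures, and $\zet_2$ is also regarded as a field. Graphs carry their path metric. For a nonempty finite subset $A$ of a metric space, $\mst(A)$ is the least length of a tree with vertex set $A$. Walking around a tree shows that every connected graph in the space whose vertex set contains $A$ has length at least $\frac12\mst(A)$. A set $S$ \emph{splits} $A$ if both $A\cap S$ and $A\setminus S$ are nonempty.

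To pass from finite sets to groups we use the following theorem of Ostrovskii \cite{Os}.
\begin{thm}\label{t:ostr}
Let $M$ be a metric space in which all balls are finite. If the finite subsets of $M$ embed into a Banach space $Y$ with uniformly bounded distortion, then $M$ embeds bi-Lipschitz into $Y$.
\end{thm}

Section~\ref{s:boolean} contains the heart of the construction, a metric on a Boolean group. In Section~\ref{s:groups} we transfer it to a finitely generated group and obtain the main result, Theorem~\ref{t:main}. The second theorem above follows from Theorem~\ref{t:partitions} of Section~\ref{s:partitions}, which can be read independently. We end with some questions.

\section{Cuts and a metric on a Boolean group}\label{s:boolean}

We first isolate a property of a metric space which makes its lamplighter embed into $\ell_1$. Then we construct a space with this property whose free space does not embed into $L_1$.

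\subsection{The spanning constant}

\begin{defin}
Let $(M,d)$ be a finite metric space. For $\nu\colon 2^M\to[0,\infty)$ and $A\subset M$ put
\[
\nu[A]=\sum_{S\text{ splits }A}\nu(S).
\]
The \emph{spanning constant} $\spc(M)$ is the least $D\geq1$ for which some $\nu$ satisfies
\[
\nu[\{x,y\}]\leq D\,d(x,y)\quad(x,y\in M),\qquad \nu[A]\geq\mst(A)\quad(\emptyset\neq A\subset M).
\]
For infinite $M$ we let $\spc(M)$ be the supremum over finite subsets.
\end{defin}

This constant is invariant under rescaling and does not increase on passing to a subset. A set which splits $A$ splits an edge of every tree on $A$, so the first inequality implies $\nu[A]\leq D\mst(A)$. The next proof is the construction of walls on wreath products from \cite{CSV}.

\begin{prop}\label{p:lamp}
If $G$ is a finitely generated group with $\spc(G)<\infty$, then $\zet_2\wr G$ embeds bi-Lipschitz into $\ell_1$.
\end{prop}
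\begin{proof}
Take a finite $M\subset G$ and a function $\nu$ witnessing $\spc(M)$. For $S\subset M$ and $x\in M$ let $S_x$ be the one of the sets $S$, $M\setminus S$ which contains $x$. For $F\subset M$ and $x\in M$ put
\[
\Phi(F,x)=\mathbf 1_F\oplus\frac12\sum_{S\subset M}\nu(S)\,e_{(S,\,S_x,\,F\setminus S_x)},
\]
where the vectors $e_{(\cdot,\cdot,\cdot)}$ are distinct elements of the unit basis of $\ell_1$. Let $A=\{x,x'\}\cup(F\triangle F')$. The terms of $\Phi(F,x)$ and $\Phi(F',x')$ corresponding to $S$ use the same basis vector exactly when $S$ does not split $A$. Hence
\[
\|\Phi(F,x)-\Phi(F',x')\|_1=|F\triangle F'|+\nu[A].
\]
A shortest walk from $x$ to $x'$ visiting $A$ has length between $\mst(A)$ and $2\mst(A)$. So $\Phi$ has distortion at most $2\spc(G)$, and Theorem~\ref{t:ostr} applies.
\end{proof}

\begin{defin}
Let $M$ be a set and $o\in M$. Suppose that we are given a family of finite subsets $B\subset M$, called \emph{blocks}, each with a metric $d_B$ and a base point $p_B\in B$. Assume that the sets $B\setminus\{p_B\}$ partition $M\setminus\{o\}$, and that by repeatedly moving from $x\in B\setminus\{p_B\}$ to $p_B$ one always reaches $o$. Then the incidence graph of points and blocks is a tree. Let $g_B(x)$ be the point of $B$ nearest to $x$ in this tree. We call $M$, with the metric
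\[
d(x,y)=\sum_B d_B\big(g_B(x),g_B(y)\big),
\]
a \emph{tree of blocks}. This is the largest metric that agrees with each $d_B$ on its block.
\end{defin}

\begin{lemma}\label{l:blocks}
Let $(M,d)$ be a countable metric space and $d'$ a random metric on $M$ with $d'\geq d$ and $\E d'\leq Kd$. Suppose that the restriction of $d'$ to any finite set takes countably many values, and that $(M,d')$ is always a tree of blocks with spanning constants at most $D$. Then $\spc(M,d)\leq2KD$.
\end{lemma}
\begin{proof}
Fix a finite $M_0\subset M$ and a value of $d'$. Only finitely many maps $g_B$ are nonconstant on $M_0$. For each of these blocks take $\nu_B$ witnessing $\spc(B)\leq D$, and give weight $2\nu_B(S)$ to the set $M_0\cap g_B^{-1}(S)$. The sum $\nu'$ of these weights satisfies
\[
\nu'[\{x,y\}]\leq2Dd'(x,y),\qquad \nu'[A]\geq2\sum_B\mst(g_B(A)).
\]
If $|A|\geq2$, the union of minimal trees on those sets $g_B(A)$ which are not singletons is a connected graph containing $A$. Hence $\nu'[A]$ is at least $\mst(A)$ computed for $d'$, and so also for $d$. It remains to average $\nu'$ over the values of $d'|_{M_0}$.
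\end{proof}

\subsection{A hierarchy of weights}

Let $X=\bigoplus_{\Nat}\zet_2$, with its standard basis $(e_i)$. We define weights $w_k\colon\Nat\to(0,\infty)$, each with infinite sum. They are modelled on the repeated averages of \cite{AMT}. The use of blocks of rapidly growing size is familiar from the examples in which Sudakov's minoration is not sharp, see \cite{Ta}.

Put $w_0=1$. Given $w_k$, divide $\Nat$ into consecutive finite intervals $I^k_1,I^k_2,\dots$ so long that
\begin{equation}\label{e:long}
w_k(I^k_j)\geq2^{j+2}(a^k_j+j+1),\qquad\text{where }a^k_j=\min I^k_j-1.
\end{equation}
For $k\geq1$ we also require each $I^k_j$ to be a union of some of the intervals $I^0_1,I^0_2,\dots$. Set
\[
w_{k+1}(i)=\frac{w_k(i)}{2w_k(I^k_j)},\qquad i\in I^k_j.
\]
Then $w_{k+1}(I^k_j)=\frac12$ and $w_{k+1}\leq w_k/32$, and every $w_k$ is constant on every $I^0_j$. For $x,y\in X$ define
\[
|x|_k=w_k(\{i:x_i=1\}),\qquad d(x,y)=\sum_{k=0}^\infty2^k\min\{1,|x-y|_k\}.
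\]
This is an invariant metric in which distinct points are at distance at least $1$. Moreover,
\begin{equation}\label{e:near}
|x-y|_k\leq1\quad\Longrightarrow\quad d(x,y)\leq\sum_{l\leq k}2^l+\sum_{l>k}2^l32^{k-l}\leq3\cdot2^k.
\end{equation}
In particular $d(0,e_i)\leq3$ for all $i$.

The next lemma says that a point of a $|\cdot|_{k+1}$-separated set can be recognized from a random sample of its coordinates taken with intensity $w_k$.

\begin{lemma}\label{l:decode}
Let $A\subset X$ be a finite set such that $|y-y'|_{k+1}\geq1$ for all distinct $y,y'\in A$. Then for every $x\in A$,
\[
\sum_{y\in A\setminus\{x\}}e^{-|x-y|_k}\leq\frac12.
\]
\end{lemma}
\begin{proof}
We omit the upper index $k$. For $y\in A\setminus\{x\}$ let $J(y)$ be the finite set of all $j$ with $|(x-y)\mathbf 1_{I_j}|_k\geq a_j+j+1$. By \eqref{e:long},
\begin{equation}\label{e:rest}
\sum_{j\notin J(y)}|(x-y)\mathbf 1_{I_j}|_{k+1}\leq\sum_{j\geq1}2^{-j-3}=\frac18.
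\end{equation}
So $J(y)$ is nonempty. Suppose that $\max J(y)=\max J(y')=j$ and that $y$ and $y'$ have the same first $a_j$ coordinates. Then \eqref{e:rest} gives $|y-y'|_{k+1}\leq\frac12+\frac18+\frac18<1$, whence $y=y'$. Thus at most $2^{a_j}$ points $y$ have $\max J(y)=j$. The sum in the statement is therefore at most $\sum_{j\geq1}2^{a_j}e^{-a_j-j-1}\leq\frac12$.
\end{proof}

\begin{prop}\label{p:spX}
We have $\spc(X)\leq96$.
\end{prop}
\begin{proof}
Let $M\subset X$ be finite with at least two points. For $k\geq0$ select each $i\in\Nat$ independently with probability $1-e^{-w_k(i)}$, and let $\Part_k$ be the partition of $M$ according to the values of the selected coordinates. Two points $x,y$ lie in the same cell with probability $e^{-|x-y|_k}$. Put $\nu(M)=0$ and
\[
\nu(S)=\mathbf 1_{\{|S|=1\}}+\sum_{k\geq0}2^k\,\Prob(S\in\Part_k),\qquad S\neq M.
\]
For $x\neq y$ we have $\nu[\{x,y\}]=2+2\sum_k2^k(1-e^{-|x-y|_k})\leq4d(x,y)$.

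Let $A\subset M$ have at least two points. Put $A_0=A$, and let $A_{k+1}$ be a maximal subset of $A_k$ whose distinct points satisfy $|y-y'|_{k+1}\geq1$. For large $k$ the set $A_k$ is a singleton. By \eqref{e:near}, every point of $A_k$ is within distance $6\cdot2^k$ of $A_{k+1}$, so
\[
\mst(A)\leq6\sum_{k\geq0}2^k(|A_k|-1).
\]
By Lemma~\ref{l:decode}, a given point of $A_{k+1}$ is, with probability at least $\frac12$, the only point of $A_{k+1}$ in its cell of $\Part_k$. If $|A_{k+1}|\geq2$, such a cell splits $A$. Hence
\[
\nu[A]\geq|A|+\sum_{k\geq0}2^{k-1}(|A_{k+1}|-1)\geq\frac14\sum_{k\geq0}2^k(|A_k|-1)\geq\frac{\mst(A)}{24}.
\]
So $24\nu$ is as required.
\end{proof}

\subsection{The free space over \texorpdfstring{$X$}{X}}

Following Khot and Naor \cite{KN}, we test embeddings of $\F(X)$ on the uniform measures on the cosets of a linear code. Our weights are very far from uniform, so the code has to be adapted to them. The first step of the next proof is a linear form of the secret sharing scheme of Komargodski, Naor and Yogev \cite{KNY}, in which the size of the $j$-th share depends only on $j$.

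\begin{lemma}\label{l:code}
Let $[n]=I^0_1\cup\dots\cup I^0_t$, and let $\pi$ be a probability measure on $[n]$ which is constant on each $I^0_j$. There are a finite vector space $V$ over $\zet_2$ and vectors $\tau,g_1,\dots,g_n\in V$ such that
\begin{enumerate}[(i)]
\item if $x\in\zet_2^n$ and $\sum_ix_ig_i=\tau$, then $\pi(\{i:x_i=1\})\geq1/128$;
\item if $\xi\in V^*$ and $\xi(\tau)=1$, then $\pi(\{i:\xi(g_i)=1\})\geq1/128$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $I_j=I^0_j$. Let $\mathcal B$ be the family of all $J\subset[t]$ with $\sum_{j\in J}\pi(I_j)<\frac12$. Let $U$ be the space of functions $\mathcal B\to\zet_2$ and $\tau\in U$ the constant function $1$. Let $U_j$ consist of the functions which vanish at all sets containing $j$ and whose value at $J$ depends only on $J\cap[j]$. Then $\dim U_j\leq2^{j-1}$, and for $J\subset[t]$,
\begin{equation}\label{e:access}
\tau\in\sum_{j\in J}U_j\quad\Longleftrightarrow\quad J\notin\mathcal B.
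\end{equation}
Indeed, if $J\in\mathcal B$, then all functions in this sum vanish at $J$. If $J\notin\mathcal B$, then no $J'\in\mathcal B$ contains $J$. So $\tau$ is the sum over $j\in J$ of the indicators of $\{J'\in\mathcal B:\min(J\setminus J')=j\}$, and the $j$-th indicator belongs to $U_j$.

Fix $j$ and put $m=|I_j|$. By \eqref{e:long}, $m\geq2^{j+3}$. Let $Z_j$ be a vector space of dimension $\lceil m/4\rceil$, so that $\dim(U_j\oplus Z_j)\leq m/2$. We claim that there are $g_i\in U_j\oplus Z_j$, $i\in I_j$, such that
\begin{enumerate}[(a)]
\item $\sum_{i\in E}g_i\notin U_j$ whenever $E\subset I_j$ and $0<|E|\leq m/64$;
\item every nonzero functional on $U_j\oplus Z_j$ is nonzero at $g_i$ for more than $m/64$ indices $i\in I_j$.
\end{enumerate}
Choose the vectors independently and uniformly. The binary entropy of $1/64$ is less than $1/8$, so $I_j$ has at most $2^{m/8}$ subsets of size at most $m/64$. Hence (a) fails with probability at most $2^{m/8-m/4}$, and (b) fails with probability at most $2^{m/2+m/8-m}$. The claim follows because $m\geq16$.

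Put $V=U\oplus Z_1\oplus\dots\oplus Z_t$. Suppose that $\sum_ix_ig_i=\tau$, and let $J$ be the set of those $j$ for which $x$ does not vanish on $I_j$. Looking at the component in $Z_j$ we see that $\sum_{i\in I_j}x_ig_i\in U_j$ for every $j$. So $J\notin\mathcal B$ by \eqref{e:access}, and (a) gives (i). Next suppose that $\xi(\tau)=1$. By \eqref{e:access}, the set of those $j$ for which $\xi$ vanishes on $U_j$ belongs to $\mathcal B$. Applying (b) to the remaining $j$ gives (ii).
\end{proof}

\begin{prop}\label{p:freeX}
For every $L\in\Nat$ there is a finite set $X_L\subset X$ such that every embedding into $L_1$ of the probability measures on $X_L$, with the transportation cost metric, has distortion at least $2^{L-16}$.
\end{prop}
\begin{proof}
Choose $[n]=I^0_1\cup\dots\cup I^0_t$ with $w_L([n])\geq1$. Put $X_L=\zet_2^n$ and $\pi=w_L/w_L([n])$. With the notation of Lemma~\ref{l:code}, let $q(x)=\sum_ix_ig_i$ for $x\in X_L$. By (ii) there is $v\in X_L$ with $q(v)=\tau$. Let $\mu_x$ be the uniform probability measure on $x+\ker q$. By \eqref{e:near} and by (i), respectively,
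\begin{equation}\label{e:cosets}
\|\mu_{x+e_i}-\mu_x\|\leq3,\qquad\|\mu_{x+v}-\mu_x\|\geq\min_{q(u)=\tau}d(0,u)\geq\frac{2^L}{128}.
\end{equation}
We claim that every $f\colon X_L\to L_1$ which is constant on the cosets of $\ker q$ satisfies
\begin{equation}\label{e:poincare}
\E_x\|f(x+v)-f(x)\|_1\leq128\sum_{i=1}^n\pi(i)\,\E_x\|f(x+e_i)-f(x)\|_1,
\end{equation}
where $x$ is uniform in $X_L$. Integrating over the measure space and over level sets, we may assume that $f$ has values in $\{0,1\}$. Then Parseval's identity gives, for every $u\in X_L$,
\[
\E_x|f(x+u)-f(x)|=4\sum_{\chi(u)=-1}|\widehat f(\chi)|^2.
\]
Every character with $\widehat f(\chi)\neq0$ has the form $\chi(x)=(-1)^{\xi(q(x))}$ with $\xi\in V^*$. So \eqref{e:poincare} follows from (ii). By \eqref{e:cosets} and \eqref{e:poincare}, the distortion is at least $2^L/(3\cdot128^2)$.
\end{proof}

\section{Lamplighters over finitely generated groups}\label{s:groups}

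We now place rescaled copies of the spaces $X_L$ in a Cayley graph. Graphical small cancellation is a standard way of doing this. The additional point is to control the spanning constant of the whole group, and we do so by approximating the Cayley graph by random trees of blocks.

Let $\Theta$ be a disjoint union of finite connected graphs $\Theta_n$. Suppose that its edges are oriented and labelled by a finite alphabet, and that two edges with the same label never have the same initial vertex or the same terminal vertex. An edge traversed backwards is read as the inverse letter. A \emph{piece} is a path without backtracking whose label can also be read along a different path in $\Theta$. Let $G(\Theta)$ be the group generated by the alphabet, with the labels of closed paths as relators.

We call $\Theta$ \emph{admissible} if each $\Theta_n$ is bipartite, its girth $\ell_n$ is a finite multiple of $100$, and its pieces have length less than $\ell_n/100$. This implies the graphical condition $C'(1/6)$. We need the following two consequences of that condition, see \cite[Sections 1 and 2]{GS} and also \cite{Gr}. The second one is Strebel's description of geodesic bigons, combined with the graphical van Kampen lemma.

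\begin{fact}\label{f:sc}
Let $\Theta$ be admissible and let $\Gamma$ be the Cayley graph of $G(\Theta)$.
\begin{enumerate}[(i)]
\item Every label-preserving map $\Theta_n\to\Gamma$ is an isometric embedding, and its image contains all geodesics between its vertices. We call these images \emph{copies}.
\item Let $\alpha\neq\beta$ be geodesics in $\Gamma$ with the same endpoints and no other common vertex. Then there are decompositions $\alpha=\alpha_1\cdots\alpha_k$ and $\beta=\beta_1\cdots\beta_k$, paths $\eta_0,\dots,\eta_k$ with $\eta_0$ and $\eta_k$ trivial, and copies $R_1,\dots,R_k$ with $R_i\neq R_{i+1}$, such that $\alpha_i\eta_i\beta_i^{-1}\eta_{i-1}^{-1}$ is a simple cycle in $R_i$ for each $i$.
\end{enumerate}
\end{fact}

Fix an admissible $\Theta$, and denote by $\ell_R$ the girth of a copy $R$. A path without backtracking which lies in two different copies $R,R'$ is a piece in both, so it is shorter than $\min\{\ell_R,\ell_{R'}\}/100$. This applies to the paths $\eta_i$ in (ii). Since $\alpha_i$ and $\beta_i$ are geodesics, their lengths differ by at most $|\eta_{i-1}|+|\eta_i|$. It follows that
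\begin{equation}\label{e:sides}
|\alpha_i|,\ |\beta_i|\geq0.48\,\ell_{R_i}.
\end{equation}

Choose a spanning tree $\mathsf T$ of $\Gamma$ in which the path $\gamma_x$ from the identity to any vertex $x$ is a geodesic. For a copy $R$ and $x\in R$, the intersection $\gamma_x\cap R$ is a terminal segment of $\gamma_x$ by Fact~\ref{f:sc}(i). Denote its length by $t_R(x)$ and its first vertex by $r_R(x)$. The vertices $r_R(x)$ will be called the \emph{entries} of $R$. For $x\notin R$ put $t_R(x)=0$. The bound on pieces gives
\begin{equation}\label{e:depth}
\min\{t_R(x),t_{R'}(x)\}<\min\{\ell_R,\ell_{R'}\}/100,\qquad R\neq R'.
\end{equation}
In particular, for each $x$ at most one copy $R$ satisfies $t_R(x)\geq\ell_R/100$.

\begin{lemma}\label{l:entries}
\begin{enumerate}[(a)]
\item For every edge $xy$ outside $\mathsf T$ there is a copy $R$ with $t_R(x),t_R(y)\geq\ell_R/5$.
\item If a copy $R$ has more than one entry, then there is a copy $R'\neq R$ such that $t_{R'}(p)\geq\ell_{R'}/5$ for all entries $p$ of $R$. Any two entries of $R$ are at distance less than $\ell_R/100$.
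\end{enumerate}
\end{lemma}
\begin{proof}
The graph $\Gamma$ is bipartite, so we may assume that $|\gamma_y|=|\gamma_x|+1$. Remove the common initial segment from the geodesics $\gamma_x\cdot xy$ and $\gamma_y$, and apply Fact~\ref{f:sc}(ii) to what remains. By \eqref{e:sides}, $t_{R_k}(x)$ and $t_{R_k}(y)$ are at least $0.47\,\ell_{R_k}$. This proves (a).

For (b), note the following consequence of \eqref{e:depth}. If $z\in R$ and $R'\neq R$, then
\begin{equation}\label{e:back}
t_{R'}(z)\geq0.47\,\ell_{R'}\quad\Longrightarrow\quad t_{R'}(r_R(z))=t_{R'}(z)-t_R(z)\geq\ell_{R'}/5.
\end{equation}
Let $xy$ be an edge of $R$ with $r_R(x)\neq r_R(y)$. It does not belong to $\mathsf T$, so we may use the decomposition above. If $R_k\neq R$, apply \eqref{e:back} to $x$ and $y$ with $R'=R_k$. If $R_k=R$, then the initial vertices of $\alpha_k$ and $\beta_k$ have the entries $r_R(x)$ and $r_R(y)$. These are different, so $k\geq2$, and we apply \eqref{e:back} to these two initial vertices with $R'=R_{k-1}$.

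In both cases we find $R'\neq R$ such that $t_{R'}\geq\ell_{R'}/5$ at both $r_R(x)$ and $r_R(y)$. By \eqref{e:depth}, either of these entries determines $R'$. Since $R$ is connected, the same $R'$ works for all entries. Finally, a geodesic between two entries lies in both $R$ and $R'$, so it is a piece.
\end{proof}

\begin{prop}\label{p:random}
Let $\Theta$ be admissible and let $d$ be the word metric of $G(\Theta)$. There is a random integer-valued metric $d'$ with $d'\geq d$ and $\E d'\leq7d$, for which $G(\Theta)$ is a tree of blocks, each block being isometric to a subset of some $\Theta_n$.
\end{prop}
\begin{proof}
In each copy $R$ fix a vertex $p_R$ nearest to the identity. It is an entry. Choose independent integers $\rho_R$, uniformly distributed in $[\ell_R/10,\ell_R/5]$, and put
\[
R^+=\{x\in R:t_R(x)\geq\rho_R\}.
\]
These sets are disjoint by \eqref{e:depth}. Let $\hat x$ denote the predecessor of $x\neq1$ in $\mathsf T$. Our blocks are the sets $R^+\cup\{p_R\}$ with base point $p_R$, and the pairs $\{\hat x,x\}$ with base point $\hat x$, for all $x\neq1$ that lie in no $R^+$. Each block carries the metric $d$. Its base point is strictly nearer to the identity than its other points, so we obtain a tree of blocks. Its metric $d'$ dominates $d$ and agrees with $d$ on each block.

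It suffices to show that $\E d'\leq7$ on the edges of $\Gamma$. On edges outside $\mathsf T$ we have $d'=1$ by Lemma~\ref{l:entries}(a). Also $d'(\hat y,y)=1$ unless $t_R(y)=\rho_R$ for some $R$. In that case put $p=r_R(y)$. By Lemma~\ref{l:entries}(b), the points $p$ and $p_R$ either coincide or lie in a common block. Hence
\[
d'(y,p)\leq d(y,p_R)+d(p_R,p)\leq\rho_R+\ell_R/50\leq\ell_R/4.
\]
It follows by induction that $d'(\hat y,y)\leq c(y)$, where
\[
c(y)=\begin{cases}\displaystyle\frac{\ell_R}4+\sum_{z\in\gamma_y,\ 0<t_R(z)<t_R(y)}c(z)&\text{if $t_R(y)=\rho_R$ for some $R$,}\\[2mm]1&\text{otherwise.}\end{cases}
\]

We prove that $\E c(y)\leq7$ by induction on the length of $\gamma_y$. Only a copy with $t_R(y)\geq\ell_R/10$ can occur in the first case. There is at most one such copy, and the event $\rho_R=t_R(y)$ has probability at most $10/\ell_R$. On this event the sum has at most $\ell_R/5$ terms, and those with $t_R(z)\geq\ell_R/100$ are equal to $1$ by \eqref{e:depth}. There are fewer than $\ell_R/100$ other terms. They do not depend on $\rho_R$, because $t_R<\ell_R/100$ on the whole of $\gamma_z$. Therefore
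\[
\E c(y)\leq1+\frac{10}{\ell_R}\Big(\frac{\ell_R}4+\frac{\ell_R}5+\frac{7\ell_R}{100}\Big)\leq7.\qedhere
\]
\end{proof}

It remains to turn metric spaces into admissible graphs. For a graph $H$, let $H^{(s)}$ be the graph obtained by dividing every edge into $s$ edges.

\begin{lemma}\label{l:graph}
For every finite metric space $M$ with at least three points there is a finite connected graph $H$ of maximal degree at most $3$, containing a cycle, such that for all $s$ the space $M$ embeds into $H^{(s)}$ with distortion at most $3$ and $\spc(H^{(s)})\leq14\spc(M)$.
\end{lemma}
\begin{proof}
Rescale $M$ so that all nonzero distances are at least $1$, and let $m=|M|$. For each $x\in M$ arrange the points of $\{x\}\times M$ in a path. For each pair $x\neq y$ join $(x,y)$ and $(y,x)$ by a new path of length $\lceil md(x,y)\rceil$, which we call an \emph{arc}. This defines $H$. The distance between $(x,x)$ and $(y,y)$ in $H^{(s)}$ lies between $smd(x,y)$ and $3smd(x,y)$.

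Delete one uniformly chosen edge from each arc of $H^{(s)}$. Take as blocks all the remaining edges, and the set $\{(x,x):x\in M\}$ with the metric $3smd$. We get a tree of blocks whose metric $d'$ dominates that of $H^{(s)}$. Consider an edge in the arc between $(x,y)$ and $(y,x)$, and let $\ell\geq smd(x,y)$ be the length of this arc in $H^{(s)}$. The edge is deleted with probability $1/\ell$, and then the $d'$-distance between its ends is at most $\ell+2sm+3smd(x,y)\leq6\ell$. So $\E d'\leq7$ on all edges, and Lemma~\ref{l:blocks} applies.
\end{proof}

\begin{lemma}\label{l:label}
Let $(H_n)$ be finite connected graphs of maximal degree at most $3$, each containing a cycle. There are $s_n\to\infty$ such that the disjoint union of the graphs $H_n^{(s_n)}$ has an admissible labelling.
\end{lemma}
\begin{proof}
We choose the numbers $s_n$ successively among the multiples of $100$. Then $H_n^{(s_n)}$ is bipartite and its girth is a multiple of $s_n$. Orient the edges at each original vertex away from it, and give them distinct labels from $\{c_1,c_2,c_3\}$. The other edges form disjoint paths of length $s_n-2$. Orient each of these paths and label it by the next unused segment of the infinite word $aba^2ba^3b\cdots$.

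With $s_1,\dots,s_{n-1}$ fixed, the segments used for $H_n^{(s_n)}$ lie among the first $O(s_n)$ letters, where consecutive letters $b$ are $O(\sqrt{s_n})$ apart. A path of length $s_n/100$ without backtracking contains at least $s_n/200-2$ consecutive edges labelled by $a$ or $b$. So if $s_n$ is large enough, its label contains a word $(ba^jb)^{\pm1}$. Such a word is read along only one path in the whole union. Since the label of a path and one of its edges determine the path, it is not a piece.
\end{proof}

\begin{thm}\label{t:main}
There is a finitely generated group $G$ such that $\zet_2\wr G$ embeds bi-Lipschitz into $\ell_1$, while the finitely supported probability measures on $G$, with the transportation cost metric, do not embed bi-Lipschitz into $L_1$. In particular, $\F(G)$ does not embed bi-Lipschitz into $L_1$, and $G$ does not embed stochastically into trees.
\end{thm}
\begin{proof}
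Apply Lemma~\ref{l:graph} to the spaces $X_L$ of Proposition~\ref{p:freeX}, and Lemma~\ref{l:label} to the resulting graphs. We get an admissible $\Theta$. By Proposition~\ref{p:spX}, its components have spanning constant at most $14\cdot96$. Put $G=G(\Theta)$. Proposition~\ref{p:random} and Lemma~\ref{l:blocks} give $\spc(G)\leq14^2\cdot96$, so $\zet_2\wr G$ embeds into $\ell_1$ by Proposition~\ref{p:lamp}.

By Fact~\ref{f:sc}(i), each $X_L$ embeds into $G$ with distortion at most $3$. The same is then true of the corresponding spaces of probability measures, and Proposition~\ref{p:freeX} excludes an embedding into $L_1$. A stochastic embedding of $G$ into trees would embed the spaces $\F(X_L)$ into $L_1$ with uniformly bounded distortion \cite{BMSZ}, so it is excluded as well.
\end{proof}

Proposition~\ref{p:random} has one more consequence. Gartland \cite{Ga} proved that $\F(G)$ is isomorphic to $\ell_1$ for every infinite hyperbolic group $G$. The converse fails.

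\begin{cor}\label{c:nonhyp}
There is a finitely generated group $G$ which is not hyperbolic and for which $\F(G)$ is isomorphic to $\ell_1$.
\end{cor}
\begin{proof}
Let every $H_n$ in Lemma~\ref{l:label} be a triangle. The resulting group $G$ contains isometric cycles of unbounded length, so it is not hyperbolic. Each block in Proposition~\ref{p:random} is a subset of a cycle. Deleting a uniformly chosen edge of that cycle turns the block into a weighted path and at most doubles expected distances. Doing so independently in all blocks, we get a random tree with vertex set $G$ and integer edge lengths, whose metric $d''$ satisfies $d''\geq d$ and $\E d''\leq14d$.

All these trees embed isometrically into one separable $\Rea$-tree: record the vertices and the edge lengths along the path from the identity. By \cite[Theorem A]{Ga}, the free space of an infinite, proper, purely $1$-unrectifiable metric space which admits such a random embedding into an $\Rea$-tree is isomorphic to $\ell_1$.
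\end{proof}

\section{Random partitions from embeddings of free spaces}\label{s:partitions}

In this section the metric space is arbitrary, and we start from an embedding of its free space.

\begin{thm}\label{t:partitions}
There is a universal constant $C$ with the following property. Let $M$ be a metric space with $n\geq4$ points, let $T=\lceil\log_2\log_2n\rceil$, and suppose that $\F(M)$ is $D$-isomorphic to a subspace of $L_1$. Then for every $\Delta>0$ there is a random partition of $M$ into sets of diameter at most $\Delta$ which separates any $x,y\in M$ with probability at most
\[
CD\,T^2\log(2T)\,\frac{d(x,y)}{\Delta}.
\]
\end{thm}

We shall cut the space along randomly sampled level sets of the embedding. One round of cutting replaces the number of small balls needed to cover a cell by roughly its square root, so $T$ rounds will be enough.

\subsection{One round of cutting}

Throughout this subsection $Y$ is a finite metric space of diameter at most $1$, and $\F(Y)$ is $D$-isomorphic to a subspace of $L_1$.

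\begin{fact}\label{f:coarea}
There is $\nu\colon2^Y\to[0,\infty)$ such that
\begin{enumerate}[(a)]
\item $\nu[\{x,y\}]\leq Dd(x,y)$ for $x,y\in Y$;
\item $\sum_{S\ni x}\nu(S)\leq2D$ for $x\in Y$;
\item $\int g\,d\sigma\leq\sum_S\nu(S)|\sigma(S)|$ for every signed measure $\sigma$ on $Y$ and every $1$-Lipschitz $g\colon Y\to[-1,1]$.
\end{enumerate}
\end{fact}
\begin{proof}
Let $J\colon\F(Y)\to L_1$ be linear with $\|\sigma\|\leq\|J\sigma\|_1\leq D\|\sigma\|$. Fix $o\in Y$ and put $f_\omega(x)=J(\delta_x-\delta_o)(\omega)$. Let $S(\omega,t)$ be $\{f_\omega>t\}$ for $t>0$ and $\{f_\omega<t\}$ for $t<0$. None of these sets contains $o$. For $\emptyset\neq S\neq Y$ let $\nu(S)$ be the measure of $\{(\omega,t):S(\omega,t)=S\}$. Put $\nu(\emptyset)=0$ and $\nu(Y)=1$.

Then $\nu[\{x,y\}]=\|J(\delta_x-\delta_y)\|_1$. This gives (a), and taking $y=o$ gives (b). Since $f_\omega=\int\operatorname{sgn}(t)\mathbf 1_{S(\omega,t)}\,dt$, we also have
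\[
\int g\,d\sigma\leq|\sigma(Y)|+\big\|J(\sigma-\sigma(Y)\delta_o)\big\|_1\leq\sum_S\nu(S)|\sigma(S)|.\qedhere
\]
\end{proof}

Fix $0<\rho\leq\frac18$, and put
\[
\lambda=4\rho^{-1}\ln(1/\rho),\qquad Q=128D^3\lambda\rho^{-4}.
\]
Let $\Fam$ be a random family which contains each $S\subset Y$ independently with probability $1-e^{-\lambda\nu(S)}$, and let $\Part$ be the partition of $Y$ generated by $\Fam$. By Fact~\ref{f:coarea}(a), $\Part$ separates $x$ and $y$ with probability at most $\lambda Dd(x,y)$.

The next proof tests the embedding on measures with random signs, in the spirit of the lower bounds in \cite{NS,GO}. The separated sets which carry these measures are constructed as in the Ramsey partitions of Mendel and Naor \cite{MN}.

\begin{lemma}\label{l:round}
Let $Z\subset Y$ be covered by at most $m$ balls of radius $r\geq0$, and let $\pi$ be a positive measure supported on $Z$. There is a set $Z'\subset Z$, depending on $\Fam$, such that $\E\pi(Z\setminus Z')\leq3\rho\,\pi(Z)$ and, for every $P\in\Part$, the set $Z'\cap P$ is covered by at most $Q\sqrt m$ balls of radius $r+\rho$.
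\end{lemma}
\begin{proof}
Let $N$ be the set of the given centres and let $\theta=\rho^3/(64D^2\sqrt m)$. From each $S\subset Y$ remove balls $B(c,r+\rho)$, $c\in N$, one at a time, as long as one of them meets the remainder in a set of measure greater than $\theta\pi(S)$. Call the final remainder $S^\circ$. Then $S\setminus S^\circ$ is covered by at most $1/\theta$ such balls, and
\begin{equation}\label{e:light}
\pi\big(S^\circ\cap B(c,r+\rho)\big)\leq\theta\pi(S),\qquad c\in N.
\end{equation}
Let $W$ be the set of all $x\in Z$ with $\sum_{S:\,x\in S\setminus S^\circ}\nu(S)<\rho/4$. We claim that $\pi(W)\leq\rho\,\pi(Z)$.

Choose a uniformly random order on $N$ and, independently, a uniformly random $i\in\{0,1\}$. For $c\in N$ let $A_c$ be the set of all $x\in W\cap B(c,r+i\rho)$ for which $c$ is the first element of $N\cap B(x,r+(i+1)\rho)$. If $c$ precedes $c'$, then the points of $A_{c'}$ lie outside $B(c,r+(i+1)\rho)$. So distinct sets $A_c$ are more than $\rho$ apart. For $x\in W$ write $n_l=|N\cap B(x,r+l\rho)|$. The probability $p(x)$ that $x$ belongs to some $A_c$ satisfies
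\[
p(x)=\frac12\Big(\frac{n_0}{n_1}+\frac{n_1}{n_2}\Big)\geq\sqrt{\frac{n_0}{n_2}}\geq\frac1{\sqrt m}.
\]
Take independent random signs $(\varepsilon_c)$ and put
\[
\sigma=\sum_{c\in N}\varepsilon_c\sum_{x\in A_c}\frac{\pi(x)}{p(x)}\,\delta_x.
\]
The function equal to $\varepsilon_c\rho/2$ on $A_c$ extends to a $1$-Lipschitz function $Y\to[-1,1]$. So Fact~\ref{f:coarea}(c) gives
\begin{equation}\label{e:test}
\frac\rho2\,\pi(W)\leq\sum_S\nu(S)\,\E|\sigma(S\setminus S^\circ)|+\sum_S\nu(S)\,\E|\sigma(S^\circ)|.
\end{equation}
We have $\E|\sigma(S\setminus S^\circ)|\leq\pi(W\cap(S\setminus S^\circ))$. By the definition of $W$, the first sum is thus at most $\frac\rho4\pi(W)$. To estimate the second sum we use \eqref{e:light}:
\begin{align*}
\E|\sigma(S^\circ)|^2&=\sum_{c\in N}\ \sum_{x,y\in W\cap S^\circ}\pi(x)\pi(y)\frac{\Prob(x,y\in A_c)}{p(x)p(y)}\\
&\leq\sqrt m\sum_{x\in W\cap S}\pi(x)\sum_{c\in N}\frac{\Prob(x\in A_c)}{p(x)}\,\pi\big(S^\circ\cap B(c,r+\rho)\big)\\
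&\leq\theta\sqrt m\,\pi(W\cap S)\,\pi(S).
\end{align*}
Now \eqref{e:test}, the Cauchy--Schwarz inequality and Fact~\ref{f:coarea}(b) yield
\[
\frac\rho4\,\pi(W)\leq2D\big(\theta\sqrt m\,\pi(W)\,\pi(Z)\big)^{1/2},
\]
which proves the claim.

Let $Z'$ consist of the points of $Z$ which lie in $S\setminus S^\circ$ for some $S\in\Fam$, and which lie in at most $2D\lambda/\rho$ members of $\Fam$. For a point of $Z\setminus W$ the first condition fails with probability at most $e^{-\lambda\rho/4}=\rho$. The second fails with probability at most $\rho$, by Fact~\ref{f:coarea}(b) and Markov's inequality. Hence $\E\pi(Z\setminus Z')\leq3\rho\,\pi(Z)$. All points of a cell $P$ belong to the same members of $\Fam$. So $Z'\cap P$ is covered by at most $2D\lambda/(\rho\theta)=Q\sqrt m$ balls of radius $r+\rho$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{t:partitions}]
Put $K=CDT^2\log(2T)$. It is enough to prove the following. If $Y\subset M$ has diameter at most $R$, then $Y$ has a random partition into sets of diameter at most $R/2$ which separates $x$ and $y$ with probability at most $Kd(x,y)/R$. Indeed, choose $j$ with $2^j\Delta\geq\diam M$, apply this successively to all cells with $R=2^j\Delta,2^{j-1}\Delta,\dots,2\Delta$, and sum the probabilities. Since $\F(Y)$ is a subspace of $\F(M)$, after rescaling to $R=1$ we are in the setting of the previous subsection. We take $\rho=1/(8T)$.

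Let $\pi$ be a probability measure on $Y$. Start with $Z=Y$, which is covered by at most $n$ balls of radius $0$. Apply Lemma~\ref{l:round} in $T$ rounds, using an independent copy of $\Fam$ in each round and treating the retained part of each current cell separately. The result is a random partition $\mathcal Q$ of $Y$ with
\begin{equation}\label{e:sep}
\Prob(\mathcal Q\text{ separates }x,y)\leq T\lambda D\,d(x,y),\qquad x,y\in Y.
\end{equation}
The retained part of each cell $P\in\mathcal Q$ is covered by balls of radius $T\rho=\frac18$, with centres in a set $N_P$ of size at most $Q^2n^{2^{-T}}\leq2Q^2$. Call $x\in P$ \emph{covered} if $d(x,N_P)\leq\frac18$. The expected measure of the covered points is at least $1-3T\rho>\frac12$.

The distributions of pairs $(\mathcal Q,(N_P))$ satisfying \eqref{e:sep} and $|N_P|\leq2Q^2$ form a compact convex set. As $\pi$ was arbitrary, the minimax theorem provides one such distribution under which every point is covered with probability at least $\frac12$.

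We finish with the rounding of Calinescu, Karloff and Rabani \cite{CKR}. Sample $(\mathcal Q,(N_P))$, a uniform radius $u\in[\frac18,\frac14]$ and a uniformly random order on each $N_P$. Assign $x\in P$ to the pair $(P,c)$, where $c$ is the first element of $N_P$ with $d(x,c)\leq u$, if there is one. Points assigned to the same pair form a cluster of diameter at most $\frac12$. Repeat this independently on the unassigned points, forming new clusters each time, until all points are assigned.

Fix $x$ and $y$. Call a trial \emph{bad} if it assigns at least one of them but does not put them in the same cluster. Suppose that they lie in the same cell $P$, and list $N_P$ by increasing distance from $\{x,y\}$. In a bad trial there is an $i$ such that the ball of radius $u$ about the $i$-th centre contains exactly one of $x,y$, and this centre precedes the previous $i-1$ centres in the random order. For a given $i$ this has probability at most $8d(x,y)/i$. Together with \eqref{e:sep}, a trial is bad with probability at most
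\[
\big(T\lambda D+8+8\ln(2Q^2)\big)\,d(x,y).
\]
Each trial assigns $x$ or $y$ with probability at least $\frac12$, so the final partition separates them with at most twice this probability. Since $T\lambda=32T^2\ln(8T)$ and $\ln Q=O(\ln D+\ln(2T))$, this is at most $Kd(x,y)$ for a suitable universal $C$.
\end{proof}

\section{Questions}

Theorem~\ref{t:main} shows that random trees are not necessary for embedding a lamplighter. For free spaces the corresponding problem remains open.

\begin{question}
Suppose that $\F(M)$ embeds isomorphically into $L_1$. Does $M$ embed stochastically into trees? Can at least the dependence on $n$ be removed from Theorem~\ref{t:partitions}?
\end{question}

The sets $X_L$ of Proposition~\ref{p:freeX} grow extremely fast with $L$, so our example gives only a very slowly growing gap for finite spaces.

\begin{question}
How large can the $L_1$-distortion of $\F(M)$ be if $M$ has $n$ points and $\spc(M)\leq96$?
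\end{question}

Finally, the groups of Section~\ref{s:groups} are given by infinite presentations.

\begin{question}
Can the group in Theorem~\ref{t:main}, or the one in Corollary~\ref{c:nonhyp}, be finitely presented?
\end{question}

\end{document}
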